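# Surgery obstructions on nonorientable closed manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** The paper solves the oozing problem for nonorientable manifolds with finite fundamental group $\pi$, for surgery up to homotopy equivalence and up to weakly simple homotopy equivalence. We express the surgery obstruction of a normal map of closed manifolds through explicit classes in $H_i(\pi;\mathbb F_2)$ with $i\le 4$. This describes the subgroup of the Wall group that is realized by closed manifolds. The signature components of the assembly map vanish. The Arf component of degree $j$ is nonzero for some finite group with orientation character if and only if $j+2$ is a sum of two powers of $2$.

## 1. Introduction

Let $f:M\to X$ be a degree one normal map of closed connected topological manifolds of dimension $n\ge5$, with $\pi=\pi_1(X)$ finite. We write $w$ both for the orientation character $\pi\to\{\pm1\}$ and for its class in $H^1(\pi;\mathbb F_2)$. The surgery obstruction $\sigma(f)$ may be taken in any of the Wall groups
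$$
L^s_n(\pi,w)\to L'_n(\pi,w)\to L^h_n(\pi,w).\tag{1.1}
$$
The middle group belongs to *weakly simple* homotopy equivalences, whose torsion lies in $SK_1(\mathbb Z\pi)$. The *oozing problem* asks which elements of these groups are obstructions of normal maps of closed manifolds, and asks for a formula for the map
$$
\sigma:[X,G/TOP]\to L_n(\pi,w)
$$
of the surgery exact sequence (see [17] and [22]).

The obstruction factors through the assembly map. At the prime $2$ this map has components
$$
\mathcal I_j:H_j(\pi;\mathbb Z^w_{(2)})\to L'_j(\pi,w)_{(2)},\qquad
\kappa_j:H_j(\pi;\mathbb F_2)\to L'_{j+2}(\pi,w)_{(2)}\qquad(j\ge0).\tag{1.2}
$$
Let $c:X\to B\pi$ be the classifying map, $k(f)\in H^{4*+2}(X;\mathbb F_2)$ the Kervaire–Sullivan class, and $v_+$ the total Wu class of the oriented bundle $\tau_X\oplus\det\tau_X$. Denote by $x_j(f)$ the component of degree $j$ of $c_*(v_+^2k(f)\cap[X])$. Then
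$$
\sigma(f)=\sum_{j\equiv n}\mathcal I_j(l_j(f))+\sum_{j\equiv n-2}\kappa_j(x_j(f))\tag{1.3}
$$
for certain integral classes $l_j(f)$ (see [7], [8, §1], [19], and [21]). Here and below congruences are modulo $4$. The problem is thus to understand the two infinite families (1.2).

For oriented manifolds this was done by Milgram [14] and by Hambleton, Milgram, Taylor and Williams [8]. They proved that $\mathcal I_j=0$ for $j>0$ and expressed all the maps $\kappa_j$ through $\kappa_0,\dots,\kappa_4$. Cappell and Shaneson had shown that $\kappa_3$ can be nonzero [2]. Hambleton and Ünlü recently found a group with $\kappa_4\ne0$ [11].

For arbitrary $w$, Hambleton solved the problem in the projective groups $L^p$, using two splitting invariants $A$ and $B$ [6]. In the groups (1.1), the Browder–Livesay invariant and its iterates give necessary conditions for realization (see [2], [6], and [13]). Jimenez, Muranov and Repovš combined $A$ and $B$ into one obstruction to splitting along a submanifold pair [12]. The nonorientable case of the problem heads the list of open problems in [7, §1].

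In this paper we settle that case for $L'$ and $L^h$. Put
$$
\nu=\sum_{s\ge1}w^{2^s-2}=1+w^2+w^6+\cdots,\qquad \wp(y)=y+y^2+y^4+\cdots,\tag{1.4}
$$
and define additive operations $\Psi_i$ on mod $2$ cohomology classes $y$ of degree $i$ by
$$
\Psi_1(y)=y,\qquad \Psi_2(y)=y+w^2\nu^2\wp(y^2),\qquad \Psi_3(y)=\nu^2y,\qquad \Psi_4(y)=\wp(\nu^2y).\tag{1.5}
$$
For $j\ge1$ choose $i\in\{1,2,3,4\}$ with $i\equiv j$, and define $\rho_j:H_j\to H_i$ by
$$
\langle y,\rho_jx\rangle=\langle\Psi_i(y),x\rangle .
$$
We prove that, for every finite group $\pi$ and every $w$,
$$
\mathcal I_j=0\ \text{ unless $j=0$ and $w$ is trivial},\qquad\qquad \kappa_j=\kappa_i\circ\rho_j\tag{1.6}
$$
(Theorems 3.2 and 3.9). This gives a formula for $\sigma(f)$, and a necessary and sufficient condition for realization by closed manifolds. It also shows that $\kappa_j=0$ unless $j+2$ is a sum of two powers of $2$. Every remaining value
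$$
j=0,1,2,3,4,6,7,8,10,14,15,16,18,22,\dots
$$
occurs, even in $L^h$ (Theorem 4.4). For trivial $w$, (1.6) is the theorem of [8]. The relations (1.6) hold in $L^s$ when $SK_1$ vanishes for the Sylow $2$-subgroup; we make no claim about $L^s$ otherwise.

We take from [8] the factorization of $\kappa_j$ through the ring $\mathbb Z[(1+\sqrt5)/2]$, an idea that goes back to Clauwens [3]. Wall's arithmetic then reduces the problem to forms over $\mathbb F_5\pi$. There we use the Weiss–Williams map [23] to treat the invariants as characteristic classes of representations, and we compute them on universal examples.

The paper is arranged as follows. Section 2 collects the constructions and known results that we need. In section 3 we prove (1.6). In section 4 we deduce the formula for surgery obstructions, describe the realizable elements, and construct examples.

## 2. Preliminaries

Homology and cohomology have coefficients in $\mathbb F_2$ unless others are shown. All $L$-spectra are localized at $2$, which loses nothing for finite groups [20]. An abelian group is identified with its Eilenberg–MacLane spectrum. We write $K^t$ for the Tate spectrum of a spectrum $K$ with involution, and $\widehat H^*$ for the Tate cohomology of an involution.

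For a ring $A$ with involution, let $\mathbb L(A)$ be the periodic quadratic $L$-spectrum and $K(A)$ the connective $K$-theory spectrum, both defined with free modules. Duality is an involution on $K(A)$. There is a natural map
$$
\Xi:\mathbb L(A)\to K(A)^t .
$$
It is also defined on symmetric $L$-theory, respects tensor products, and induces the rank and torsion maps of the Rothenberg sequences (see [23], [24], and also [1]).

By a *pair* $E$ we mean a spectrum $L$, a bounded below spectrum $K$ with involution, and a map $L\to K^t$. Thus $\Xi$ defines a pair $E(A)$. Put
$$
E^S=\text{fibre of }\ L\to(\tau_{\le1}K)^t .\tag{2.1}
$$
If $K$ is $1$-connected, then $E^S=L$.

The homotopy groups of $E(A)^S$ are Wall's groups $L^S_n(A)$. Replacing $\tau_{\le1}K(A)$ by $\tau_{\le1}K(A)/\Sigma U$, for an invariant subgroup $U\subset K_1(A)$, gives the spectrum $\mathbb L^U(A)$ of round $L$-groups [9]. We write $L^K$ when $U=K_1(A)$, and $L^{SK}$ when $U=SK_1(A)$. There is an exact sequence
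$$
\cdots\to\widehat H^{n+1}(K_1(A)/U)\xrightarrow{\ \partial\ }L^U_n(A)\to L^K_n(A)\to\widehat H^n(K_1(A)/U)\to\cdots.\tag{2.2}
$$

We use the following results of Wall (see [20] and [10]).

**(a)** The groups $L^S$ are Morita invariant and respect products. The groups $L^S$ and $L^{SK}$ vanish for a product of two rings exchanged by the involution. For a finite field with nontrivial involution, $L^S_*=L^K_*=0$. For $\mathbb C$ with conjugation, $L^S_n$ is $4\mathbb Z$ for even $n$, by the signature, and is $0$ for odd $n$.

**(b)** Let $F$ be a finite field of odd characteristic with trivial involution. Then $\pi_n\mathbb L(F)=0$ for $n\not\equiv0$, and $L^S_n(F)=0$ for $n\equiv0,3$. The map $\partial$ gives isomorphisms
$$
F^\times/F^{\times2}\cong L^S_1(F),\qquad \{\pm1\}\cong L^S_2(F).
$$
The second one also holds for the algebraic closure of $F$. For skew forms the degrees are shifted by $2$.

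**(c)** For an order over $\mathbb Z_p$, reduction modulo the radical preserves $\mathbb L$ and $L^K$. It preserves $L^S$ if $p$ is odd.

**(d)** Let $A$ be an order in a semisimple $\mathbb Q$-algebra which has a central unit $z$ with $\bar z=-z$. Then
$$
L^{SK}_n(A)\cong L^S_n(A\otimes\mathbb R)\times\prod_pL^{SK}_n(A\otimes\mathbb Z_p).
$$
This is Wall's arithmetic exact sequence, whose third term $CL^S$ vanishes for factors of types U and GL.

The group $Z=\{\pm1\}$ acts on $E(A)$ by changing the sign of all forms. For a bounded below spectrum $Y$ with an action of $Z$, put
$$
Y\otimes E=(Y\wedge E)_{hZ},\qquad H^*(Y)=H^*(Y_{hZ}),\qquad H_*(Y)=H_*(Y_{hZ}).
$$
Then $H^*(Y)$ is a module over $\mathbb F_2[w]$ and over the Steenrod algebra $\mathcal A$. A space $B$ with a class $w\in H^1(B)$ is regarded as the $Z$-spectrum $\Sigma^\infty\widetilde B_+$, where $\widetilde B$ is the double cover. Assembly is a map of pairs
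$$
B\pi\otimes E(A)\to E(A\pi),
$$
where $A\pi$ always carries the involution $ag\mapsto\bar a\,w(g)g^{-1}$.

Let $A$ be a ring of algebraic or $2$-adic integers, or the field $\mathbb F_5$. The spectrum
$$
P_A(\pi)=\tau_{\le1}(B\pi\otimes K(A))
$$
has $\pi_0=\mathbb Z$ and $\pi_1=A^\times\times\pi^{ab}\subset K_1(A\pi)$. Define $\mathbb L'(A\pi)$ as the homotopy pull-back of
$$
\mathbb L(A\pi)\longrightarrow\big(\tau_{\le1}K(A\pi)/\Sigma SK_1(A\pi)\big)^t\longleftarrow P_A(\pi)^t .
$$
Here $SK_1$ is taken to be zero for $A=\mathbb F_5$. The assembly map lifts canonically to $\mathbb L'(A\pi)$, and we have exact sequences
$$
\pi_{n+1}P_A(\pi)^t\xrightarrow{\ \partial\ }L^{SK}_n(A\pi)\to L'_n(A\pi)\to\pi_nP_A(\pi)^t,\tag{2.3}
$$
$$
L^h_{n+1}(A\pi)\to\widehat H^{n+1}(Wh'(A\pi))\to L'_n(A\pi)\to L^h_n(A\pi),\tag{2.4}
$$
where $Wh'(A\pi)=K_1(A\pi)/(A^\times\times\pi^{ab}\times SK_1(A\pi))$. For $A=\mathbb Z$ we recover the group $L'_n(\pi,w)$ and its assembly map.

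Next we recall the definition of the maps (1.2) (see [8, §1], [17, Appendix A], and [19]). Let $\mathbb L^\bullet$ be the symmetric $L$-spectrum of $\mathbb Z$. Its action of $Z$ is obtained from the trivial action by smashing with $S^{\lambda-1}$, where $\lambda$ is the sign representation. The Taylor–Williams splitting gives a ring map $H\mathbb Z_{(2)}\to\mathbb L^\bullet$, which factors through $MSO_{(2)}$. Hence we have a map
$$
u:H_j(Y;\mathbb Z^w_{(2)})\to\pi_j(Y\otimes\mathbb L^\bullet).
$$
In this splitting the integral components of the fundamental class of a manifold $M$ reduce modulo $2$ to $v_+^2\cap[M]$.

The element $\mathcal I_j(x)$ is the assembly of $u(x)\cdot E_8$. The map $\kappa_j$ is defined in the same way, using $H\mathbb F_2=H\mathbb Z\wedge\mathbb S/2$ and the unique extension of the Arf class to the Moore spectrum $\Sigma^2\mathbb S/2$.

Let $R=\mathbb Z[\varepsilon]$, $\varepsilon=(1+\sqrt5)/2$, with the Galois involution. Since $\varepsilon+\bar\varepsilon=1$, its quadratic and symmetric $L$-theories agree. Since $\varepsilon\bar\varepsilon=-1$, the unit of $L_*(R)$ has order $2$. We fix an extension $\mathbb S/2\to\mathbb L(R)$ of the unit. Together with $u$ and periodicity it defines a map
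$$
\mathcal H_n(Y):=\bigoplus_{j\equiv n}H_j(Y)\longrightarrow\pi_n(Y\otimes\mathbb L(R)).\tag{2.5}
$$
We use the same letter for an element of $\mathcal H_n(Y)$ and for its images over $R$, over $R/\sqrt5=\mathbb F_5$, and over $R_2=R\otimes\mathbb Z_2$.

The linear form $\operatorname{Tr}(-/\sqrt5)$ defines a transfer $L_n(R)\to L_{n+2}(\mathbb Z)$ which takes the unit to the Arf class. Therefore $\kappa_j$ is the composition
$$
H_j(\pi)\to L'_j(R\pi)\to L'_{j+2}(\mathbb Z\pi)\tag{2.6}
$$
of assembly and transfer [8, Theorem 1.16].

Let $\pi$ be a $2$-group and let $A=\mathbb Z_2$ or $R_2$. Denote by $I(A\pi)$ the free $A$-module on the conjugacy classes $[g]$, modulo the class $[1]$. Let $\Phi$ be its Frobenius-semilinear endomorphism with $\Phi[g]=[g^2]$. By [15, Theorem 6.6] there is a natural exact sequence
$$
0\to Wh'(A\pi)\xrightarrow{\ \Gamma\ }I(A\pi)\xrightarrow{\ \omega\ }\pi^{ab}\to0,\qquad
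\Gamma=(1-\tfrac12\Phi)\log,\quad \omega(a[g])=g^{\operatorname{Tr}a}.\tag{2.7}
$$

Finally, let $F$ be an algebraic extension of $\mathbb F_5$. Let $G^+(F)$ and $G^-(F)$ be the connective spectra of the groupoids of nonsingular symmetric and skew forms over $F$, with $Z$ acting by change of sign. We write $G\langle r\rangle$ for the $(r-1)$-connected cover. Tensor product gives a map of pairs
$$
G^\pm(F)\otimes E(\mathbb F_5)\to E^\pm(F),\tag{2.8}
$$
where $E^+=E$ and $E^-$ is its version for skew forms.

A *$w$-form* on a space $B$ is a local system $V$ of finite-dimensional $F$-vector spaces with a nonsingular symmetric or skew form which the monodromy multiplies by $w$. It gives a $Z$-map $B\to G^\pm(F)$, and so a homomorphism
$$
s_V:\pi_n(B\otimes E(\mathbb F_5))^S\to\pi_nE^\pm(F)^S .\tag{2.9}
$$
The map $s_V$ is additive in $V$. By (a) it vanishes for a *hyperbolic* $w$-form $W\oplus(W^*\otimes w)$. We denote by $\mathbf h$ the hyperbolic $w$-form with $W$ trivial of rank one.

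We need one more known result.

**(e)** After completion at $2$, the spectrum $G^+(\overline{\mathbb F}_5)\langle1\rangle$ is $ko\langle1\rangle$, and $G^+(\mathbb F_5)\langle1\rangle$ is the fibre of $\psi^5-1:ko\langle1\rangle\to ko\langle2\rangle$ (see [4] and [5]). The cohomology of $ko\langle1\rangle$ is $\Sigma\mathcal A/\mathcal ASq^2$, and that of $ko\langle2\rangle$ is $\Sigma^2\mathcal A/\mathcal ASq^3$. The kernel of right multiplication by $Sq^2$ on $\mathcal A$ is $\mathcal ASq^3$ (see [18]).

## 3. The assembly map for an arbitrary orientation character

The homology of a Sylow $2$-subgroup maps onto the $2$-local homology of $\pi$, and all the maps in (1.6) are natural. It is therefore enough to prove (1.6) for $2$-groups.

The map $\Gamma$ in (2.7) does not commute with the twisted involution, so we begin by correcting the involution on its target.

**Lemma 3.1.** *Let $\pi$ be a $2$-group. The sequence (2.7) is equivariant if $\pi^{ab}$ carries inversion and $I(A\pi)$ carries the involution*
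$$
a[g]\mapsto
\begin{cases}
\bar a[g^{-1}], & w(g)=1,\\
-\bar a[g^{-1}]+\Phi(\bar a[g^{-1}]), & w(g)=-1.
\end{cases}\tag{3.1}
$$
*The coboundary $\widehat H^n(\pi^{ab})\to\widehat H^{n+1}(Wh'(R_2\pi))$ is an isomorphism, and $L^{SK}_*(R_2\pi)=0$.*

*Proof.* Put $T(a[g])=\bar a[g^{-1}]$ and $W(a[g])=w(g)a[g]$. The logarithm carries the involution of $Wh'$ to $TW$. The map $T$ commutes with the nilpotent map $\Phi$, and $(W-1)\Phi=0$. Hence
$$
(1-\tfrac12\Phi)\,TW\,(1-\tfrac12\Phi)^{-1}=T\big(1+(1-\tfrac12\Phi)(W-1)\big).
$$
This is (3.1). The formula for $\omega$ shows that it induces inversion on $\pi^{ab}$.

Now let $A=R_2$. The classes with $w(g)=1$ span an invariant submodule of $I(R_2\pi)$. The involution is semilinear on this submodule and on the quotient. Since $\varepsilon+\bar\varepsilon=1$, both have zero Tate cohomology. So the coboundary is an isomorphism.

It follows that $K_1(R_2\pi)/SK_1\to(R_2\pi^{ab})^\times$ is an isomorphism on Tate cohomology. The powers of the radical give a complete filtration of the target. Its quotients are $\mathbb F_4^\times$ and $\mathbb F_4$-vector spaces with semilinear involutions, so its Tate cohomology is zero. By (c) and (a), $L^K_*(R_2\pi)=L^K_*(\mathbb F_4)=0$. The last assertion follows from (2.2). $\square$

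**Theorem 3.2.** *For every finite group $\pi$, the map $\mathcal I_j$ is zero unless $j=0$ and $w$ is trivial.*

*Proof.* Let $\pi$ be a $2$-group. Let $D=\mathbb Z[\zeta]$, with $\zeta$ a primitive $15$th root of unity and with complex conjugation.

The element $\zeta-\zeta^{-1}$ is a unit, and the involution exchanges the two factors of $D\otimes\mathbb Z_2$. For odd $p$, the ring $D\pi\otimes\mathbb Z_p$ is a product of matrix rings over discrete valuation rings, so its $SK_1$ is zero. By (a) and (c), all the $p$-adic factors in (d) vanish. Thus
$$
L^{SK}_n(D\pi)\cong L^S_n(\mathbb C\pi)^4,\tag{3.2}
$$
and this group is torsion free.

For the trivial group, (3.2) gives an element $e\in L^S_0(D)$ with signatures $(4,0,0,0)$. The ring $D$ is unramified over $\mathbb Z[\zeta+\zeta^{-1}]$, so its different has a real generator $\delta$. The linear form $\operatorname{Tr}(-/\delta)$ defines a transfer $L_0(D)\to L_0(\mathbb Z)$. The transfer of $e$ has signature $\pm8$ and hence equals $\pm E_8$.

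Up to sign, $\mathcal I_j(x)$ is therefore the transfer of the assembly of $u(x)\cdot e$. The class $\Xi(e)$ comes with a lift to $(\tau_{\ge2}K(D))^t$. Since $B\pi\otimes K(\mathbb Z)$ is connective, multiplication by $e$ takes values in $(B\pi\otimes E(D))^S$. So $\mathcal I_j$ factors through the group (3.2). But its source is finite unless $j=0$ and $w$ is trivial. $\square$

The next result reduces the Arf components to a finite field.

**Theorem 3.3.** *Let $\pi$ be a $2$-group. The transfer $L'_n(R\pi)\to L'_{n+2}(\mathbb Z\pi)$ vanishes on the kernel of the reduction $L'_n(R\pi)\to L'_n(\mathbb F_5\pi)$.*

*Proof.* Apply (d) to $R\pi$. The involution exchanges the two real places, so the real factor vanishes. The factor at $2$ vanishes by Lemma 3.1. At $p\ne2,5$ the element $\sqrt5$ is a unit, so the factor vanishes by (a) and (c). Applying (c) at $p=5$, we obtain
$$
L^{SK}_n(R\pi)\cong L^S_n(\mathbb F_5\pi).\tag{3.3}
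$$

By (2.3), the fibre of $\mathbb L'(R\pi)\to\mathbb L'(\mathbb F_5\pi)$ is then the fibre of $P_R(\pi)^t\to P_{\mathbb F_5}(\pi)^t$. This is the Tate spectrum of $\Sigma\ker(R^\times\twoheadrightarrow\mathbb F_5^\times)$, on which the inclusion of the trivial group induces an equivalence. Every element of the kernel thus comes from some $z\in L_n(R)$ that vanishes in $L_n(\mathbb F_5)$.

As $2z=0$, its transfer to $L_{n+2}(\mathbb Z)$ is zero for $n\not\equiv0$. For $n\equiv0$, the element $z$ has even rank and so vanishes in $L_n(R/2)=L_n(\mathbb F_4)$. Its transfer then has Arf invariant zero. $\square$

The map $\Xi$, followed by the rank, defines a homomorphism
$$
\theta:\pi_n(Y\otimes\mathbb L(A))\to\pi_n(Y_{hZ}\wedge H\mathbb Z)^t\to\pi_n(Y_{hZ}\wedge H\mathbb F_2)^t=\prod_mH_m(Y),
$$
and similarly for symmetric $L$-theory. It is a homological form of the self-dual Euler class of [23]. We write $Sq^{-1}=\sum\chi(Sq^r)$. Thus $Sq^{-1}a=\wp(a)$ for a class $a$ of degree one on a space. Note the identities
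$$
\wp(w^2)=w^2\nu,\qquad \nu=1+w^2\nu^2,\qquad \nu^{-1}=1+\wp(w^2).\tag{3.4}
$$

**Proposition 3.4.** *For $\xi\in\mathcal H_n(Y)$ and $y\in H^m(Y)$,*
$$
\langle y,\theta\xi\rangle=\langle\nu\,Sq^{-1}y,\ \xi\rangle.\tag{3.5}
$$

*Proof.* Apply $\theta$ to the symmetric fundamental classes over $\mathbb F_2$ of closed smooth manifolds. This is a multiplicative transformation of unoriented bordism. So it has the form $[M]\mapsto q(\tau_M)\cap[M]$, for the multiplicative class of a power series $q(t)$ with constant term $1$.

Take $M=\mathbb{RP}^r$ with $r$ even. The component of $\theta$ in $H_0$ is the Euler characteristic, which is $1$. For the group $\langle g\rangle$ of order two, assembly is an equivalence
$$
\tau_{\le1}(B\langle g\rangle_+\wedge K(\mathbb F_2))\simeq\tau_{\le1}K(\mathbb F_2\langle g\rangle).
$$
Hence the component in $H_1$ is the torsion of Poincaré duality. The diagonal $e_r\mapsto\sum_i e_i\otimes g^ie_{r-i}$ shows that this torsion is $g^{r(r+1)/2}$.

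Thus $q(t)^{r+1}$ and $(1+t)^{r+1}$ have the same coefficients of $t^r$ and $t^{r-1}$. As $r+1$ is odd, induction gives $q(t)=1+t$. So $q(\tau_M)=Sq\,v$, where $v$ is the Wu class of $M$. With $w=w_1(M)$ we have $v_+=v(1+\wp(w))$, and Wu's formula gives
$$
\langle y,\theta[M]\rangle=\langle v^2Sq^{-1}y,[M]\rangle=\langle\nu\,Sq^{-1}y,\ v_+^2\cap[M]\rangle .
$$

Since $u$ factors through $MSO_{(2)}$, this proves (3.5) for the classes $u(x)$ on spaces. Stable operations over $BZ$ are determined on spaces, so it holds for these classes on every $Y$.

The unit of $H\mathbb Z^t$ has a unique extension to $\mathbb S/2$, because $\pi_1H\mathbb Z^t=0$. We can compute it on $\mathbb S/2=\Sigma^{-1}\mathbb{RP}^2\to MO$, where the formula just proved gives $1+Sq^1$. This is $Sq^{-1}$ of the bottom class. Multiplicativity of $\Xi$ and the Cartan formula now give (3.5) on $H\mathbb Z\wedge\mathbb S/2$. Periodicity does not change $\theta$, since $\mathbb{CP}^2$ has odd Euler characteristic. $\square$

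For a space $B$ with a class $w$, let $N_n(B)\subset\mathcal H_n(B)$ be the subgroup spanned by the elements $x+\rho_jx$ with $x\in H_j(B)$, $j>4$. It is natural in $B$. We must show that $N_n(B\pi)$ assembles to zero.

A homomorphism $\mathcal H_n(B)\to\mathbb F_2$ is a series $\phi=\sum_{j\equiv n}\phi_j$ of cohomology classes. It vanishes on $N_n(B)$ exactly when
$$
\phi=\phi_0+\Psi_i(\phi_i),\qquad i\equiv n,\quad 1\le i\le4,\tag{3.6}
$$
where $\phi_0$ is present only for $n\equiv0$. We write $[\phi]_n$ for the part of a series in degrees congruent to $n$.

**Lemma 3.5.** *For every finite group $\pi$, each $\xi\in N_n(B\pi)$ has zero image in $\pi_nP_{\mathbb F_5}(\pi)^t$.*

*Proof.* Consider the fibration
$$
\Sigma\mathbb F_5^\times\to P_{\mathbb F_5}(\pi)\to\tau_{\le1}(B\pi_+\wedge H\mathbb Z)=\mathbb Z\vee\Sigma\pi^{ab}.\tag{3.7}
$$
For odd $n$, the $n$th homotopy group of the Tate spectrum of the base is $\pi^{ab}/2$. It is detected by the classes $a\in H^1(\pi)$. For even $n$, it is the sum of $\mathbb Z/2$ and the elements of order at most two in $\pi^{ab}$. It is detected by $1\in H^0(\pi)$ and by the reductions $c$ of integral classes of degree two. For these, $Sq^{-1}c=\wp(c)$.

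By (3.4) and (3.5), the corresponding series are
$$
\begin{aligned}
[\nu\wp(a)]_1&=\Psi_1(a), & [\nu]_2&=\Psi_2(w^2), & [\nu\wp(c)]_2&=\Psi_2(c),\\
[\nu\wp(a)]_3&=\Psi_3(w^2a), & [\nu]_0&=1, & [\nu\wp(c)]_0&=\Psi_4(c^2+w^2c).
\end{aligned}
$$
For the last equality put $b=w^2\nu^2c$. Then $\nu^2(c^2+w^2c)=c^2+b+b^2$, and both sides equal $\wp(c^2)+b$. All these series satisfy (3.6). So the image of $\xi$ comes from $\widehat H^n(\mathbb F_5^\times)=\mathbb Z/2$.

Let $n$ be odd. This group is then generated by $-1$. If some $g\in\pi^{ab}$ has $g^2=1$ and $w(g)=-1$, then $-1=g/\bar g$ vanishes in $\widehat H^n(\mathbb F_5^\times\times\pi^{ab})$. Otherwise $w=\chi^2$ for a character $\chi:\pi\to\mathbb F_5^\times$. This character gives a map $\mathbb F_5\pi\to\mathbb F_5$ of rings with involution, and so a retraction of $P_{\mathbb F_5}(\pi)$ onto $P_{\mathbb F_5}(1)$. The retraction takes the image of $\xi$ to a class coming from $L_n(\mathbb F_5)=0$. In both cases the image of $\xi$ is zero.

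Let $n$ be even. The generator is now the nonsquare $2$. Map $(\pi,w)$ to the group $Z$ with its nontrivial character. The class of $2$ is nonzero in $\pi_nP_{\mathbb F_5}(Z)^t$, since the norms in $\mathbb F_5^\times\times Z$ are $\pm1$ and $\pi_{n+1}H\mathbb Z^t=0$.

On the other hand, every class of even degree in $H_*(Z)$ lifts to $H_*(Z;\mathbb Z^w)$. So the image of $\xi$ in $\pi_nP_{\mathbb F_5}(Z)^t$ comes from $\pi_nP_{\mathbb Z}(Z)^t$. The group $\pi_1P_{\mathbb Z}(Z)=\{\pm1,\pm g\}$, with $\bar g=-g$, has zero Tate cohomology. Hence $\pi_nP_{\mathbb Z}(Z)^t$ is detected by the rank, which vanishes on $\xi$. Thus the image of $\xi$ is not the class of $2$. $\square$

By Lemma 3.5, every $\xi\in N_n(B\pi)$ lifts to an element
$$
\tilde\xi\in\pi_n(B\pi\otimes E(\mathbb F_5))^S .
$$
In the next three propositions $\pi$ is any finite group and $\tilde\xi$ is any such lift.

**Proposition 3.6.** *Let $V$ be a skew $w$-form on $B\pi$ over a finite field $F\supset\mathbb F_5$. Then $s_V(\tilde\xi)=0$.*

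*Proof.* Let $V$ have rank $2m$. The stable symplectic group is perfect, so $V-m\mathbf h$ lifts to $G^-(F)\langle2\rangle$. By (2.1), $s_V(\tilde\xi)=s_{V-m\mathbf h}(\tilde\xi)$ depends only on $\xi$.

By naturality we may take for $\pi$ the group of all symplectic similitudes of $F^{2m}$ with multiplier $w=\pm1$. On its diagonal subgroup $T=(F^\times)^m\times Z$ the $w$-form $V$ is hyperbolic, and $s_V=0$. So it suffices to show that $H^*(\pi)\to H^*(T)$ is injective, for then $N_n(BT)\to N_n(B\pi)$ is onto.

Let $c_i\in H^{2i}$ and $e_i\in H^{2i-1}$ be Quillen's classes for $GL_{2m}(F)$ [16]. By [4],
$$
H^*(Sp_{2m}(F))=\mathbb F_2[c_2,c_4,\dots,c_{2m}]\otimes\Lambda[e_2,e_4,\dots,e_{2m}].
$$
By the Leray–Hirsch theorem, the same monomials form a basis of $H^*(\pi)$ over $\mathbb F_2[w]$.

We have $H^*(T)=\mathbb F_2[w,t_1,\dots,t_m]\otimes\Lambda[a_1,\dots,a_m]$, with $|t_l|=2$ and $|a_l|=1$. Let $\delta$ be the derivation with $\delta t_l=a_l$ and $\delta w=0$. Since $-1$ is a square in $F$, Quillen's formulas on the diagonal matrices give
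$$
\sum_i c_i\mapsto\prod_l(1+w^2+z_l),\qquad z_l=t_l(t_l+w^2),\qquad e_i\mapsto\delta c_i .
$$
Thus $c_{2i}$ restricts to the $i$th elementary symmetric function of the $z_l$, plus an $\mathbb F_2[w]$-linear combination of the lower ones. These restrictions are algebraically independent over $\mathbb F_2[w]$. As $\delta z_l=w^2a_l$, we also have
$$
e_2e_4\cdots e_{2m}\mapsto w^{2m}\prod_{l<l'}(z_l+z_{l'})\cdot a_1\cdots a_m\ne0 .
$$
So the exterior monomials in the $e_{2i}$ restrict to linearly independent elements over $\mathbb F_2[w,t_1,\dots,t_m]$. This proves injectivity. $\square$

For symmetric forms we use the twisted squares $Sq_w=(1+w^2)Sq$. They define an action of $\mathcal A$, namely its action on the Thom spectrum of $2\lambda$. By (3.4),
$$
Sq_w^{-1}=\nu\,Sq^{-1}.
$$

**Proposition 3.7.** *Let $n\equiv2$. Let $V$ be a symmetric $w$-form on $B\pi$ over $F=\overline{\mathbb F}_5$, of rank $2m$ and with $\det V=w^m$. Then $s_V(\tilde\xi)=0$.*

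*Proof.* Put $G=G^+(F)$. The determinant gives a fibration of $Z$-spectra
$$
G\langle2\rangle\to G\langle1\rangle\xrightarrow{\ d\ }\Sigma H\mathbb F_2 .
$$
By assumption $V-m\mathbf h$ lifts to $G\langle2\rangle$. Write $\mathbb L=\mathbb L(\mathbb F_5)$. The pairing (2.8) induces a map of fibrations
$$
\begin{matrix}
G\langle2\rangle\otimes\mathbb L&\to&G\langle1\rangle\otimes\mathbb L&\to&\Sigma H\mathbb F_2\otimes\mathbb L\\
\downarrow&&\downarrow&&\downarrow\\
\mathbb L^S(F)&\to&\mathbb L^K(F)&\to&(\Sigma F^\times)^t .
\end{matrix}\tag{3.8}
$$
Indeed, $G\langle1\rangle\otimes K(\mathbb F_5)$ is connected, and its map to $\Sigma F^\times$ is determined on $\pi_1$. There it is the product of $d$ and the rank, with values in $\{\pm1\}$. So the right vertical map is $\langle\iota,\theta(-)\rangle$ followed by the inclusion of $\{\pm1\}$, where $\iota$ is the fundamental class.

The left vertical map, with values in $L^S_n(F)=\mathbb Z/2$, defines a series $\phi$ in the cohomology of $G\langle2\rangle$. We have $s_V(\tilde\xi)=\langle\phi,\xi\rangle$.

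By (e) and the Leray–Hirsch theorem, $d^*$ is onto. So the transgression
$$
\tau:H^*(G\langle2\rangle)\to H^{*+1}(\Sigma H\mathbb F_2)
$$
is injective. Diagram (3.8), together with (b) and (3.5), gives
$$
\tau\phi=[\nu\,Sq^{-1}\iota]_3=\sum_{r\ge0}\chi(Sq_w^{4r+2})\,\iota .
$$
In particular $y=\phi_2$ satisfies $\tau y=Sq^2_w\iota$. The Adem relations imply
$$
\chi(Sq^{4r+2})=\big(\chi(Sq^{4r})+\chi(Sq^{4r-2})Sq^2\big)Sq^2,\qquad Sq^3Sq^2=0 .
$$
Using the injectivity of $\tau$ and the equality $d^*\tau=0$, we obtain
$$
\phi=[\nu\,Sq^{-1}(y+Sq^2_wy)]_2,\qquad Sq_w^3y=0,\qquad Sq^2_wd=0 .\tag{3.9}
$$

Now pull back to $B\pi$. There $Sq^2_wy=y^2+w^2y$, and the second relation becomes $w^2Sq^1y=0$. Put $z=Sq^{-1}y$. By (3.4),
$$
\phi=[z+\nu z^2]_2=[z+z^2]_2+[w^2\nu^2z^2]_2 .
$$
The first term is $y$. It suffices to check this on the universal example $y=ab$, with $a,b$ of degree one, where
$$
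z+z^2=ab+a\wp(b^2)+b\wp(a^2).
$$
For the second term, note that $z$ equals $\wp(y)$ modulo $\mathcal ASq^1y$. The annihilator of $w^2$ is closed under $\mathcal A$, so $w^2z=w^2\wp(y)$. Therefore
$$
\phi=y+w^2\nu^2\wp(y^2)=\Psi_2(y),
$$
which is (3.6). $\square$

**Proposition 3.8.** *Let $n\equiv1$. Let $V$ be a symmetric $w$-form on $B\pi$ over $\mathbb F_5$, of rank $2m$ and with square discriminant. Then $s_V(\tilde\xi)=0$.*

*Proof.* Put $G=G^+(\mathbb F_5)$ and $\mathbb L=\mathbb L(\mathbb F_5)$. The class $V-m\mathbf h$ lifts to $G\langle1\rangle$. Isometries have determinant $\pm1$, so the map
$$
G\langle1\rangle\otimes K(\mathbb F_5)\to\tau_{\le1}K(\mathbb F_5)/\Sigma\{\pm1\}
$$
is null. The null-homotopy is unique, because the source is connected. We obtain a map $G\langle1\rangle\otimes\mathbb L\to\mathbb L^{\{\pm1\}}(\mathbb F_5)$.

Since $-1$ is a square, (b) shows that $L^S_n(\mathbb F_5)\to L_n^{\{\pm1\}}(\mathbb F_5)$ is injective. Choose a character of the target that is nonzero on the image. It defines a series $\phi$ in the cohomology of $G\langle1\rangle$ with $s_V(\tilde\xi)=\langle\phi,\xi\rangle$. We shall show that the pull-back of $\phi$ to any space has no terms of degree greater than one.

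Let $d,e\in H^1(G\langle1\rangle)$ be the determinant and the spinor norm. By (e) they generate the cohomology of the underlying spectrum over $\mathcal A$, and the quotient by $\mathcal Ad$ is $\Sigma\mathcal A/\mathcal ASq^3$. By the Leray–Hirsch theorem, $H^*(G\langle1\rangle)$ is free over $\mathbb F_2[w]$ and is spanned over it by $\mathcal Ad+\mathcal Ae$. We claim that on any space
$$
w^2d=0,\qquad w^2e^2=0 .\tag{3.10}
$$
The first relation follows from (3.9) by extending the field.

For the second, let $G_0$ be the fibre of the rank map $G\to H\mathbb Z$. Let $\tau$ be the transgression in the fibration $G\langle1\rangle\to G_0\to H\mathbb F_2$ given by the discriminant. The class $d$ extends to $G_0$, again by extending the field, so $\tau d=0$.

The class $\tau e$ is a linear combination of $Sq^2\iota$, $wSq^1\iota$ and $w^2\iota$. Multiplication by $2$ is a natural isometry from a form to its negative, and its square is $-1$. Thus the action of $Z$ is trivial over $S^1\subset BZ$, and $wSq^1\iota$ does not occur. The other two coefficients are computed on the generator $\langle2\rangle-\langle1\rangle$ of $\pi_0G_0$. That of $Sq^2\iota$ is the spinor norm of the interchange of two copies, and that of $w^2\iota$ is the spinor norm of $-1$. Both are the nonsquare class. Hence
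$$
\tau e=Sq^2_w\iota,\qquad \tau(Sq^3_we)=0 .
$$

By (e), the kernel of $\tau$ on the underlying spectrum is $\mathcal Ad$. The target of $\tau$ has no $w$-torsion. Subtracting an element of $\mathcal Ad$ and dividing by $w$ repeatedly, we see that the kernel of $\tau$ is $\mathbb F_2[w]\mathcal Ad$. On a space, $Sq_w^3e=w^2e^2$ is therefore a universal multiple of $d^4$. The case $w=0$ shows that this multiple is zero. This proves (3.10).

On a space, Steenrod operations take a class of degree one to zero or to one of its $2^r$th powers. By (3.10), the terms of $\phi$ of degree greater than one are thus
$$
\sum_{l\ge1}\alpha_l\,w^{4l}e+\sum_{r\ge2}w\,(\beta_r\,e^{2^r}+\gamma_r\,d^{2^r}),\tag{3.11}
$$
with universal coefficients in $\mathbb F_2$. We determine them on two examples.

First take the group $\mathbb F_5^\times\times Z$ and the hyperbolic $w$-form on the standard character of the first factor. Here $d=0$, and $e$ is the generator of $H^1(\mathbb F_5^\times)$, so $e^2=0$. Since $s_V=0$, the series $\phi$ vanishes on $N_n$. Hence all $\alpha_l$ are zero.

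Next take $S^1\times\mathbb{RP}^\infty$, with $w$ the generator of $H^1(S^1)$. Let $\chi$ be the $w$-form of rank one on $S^1$ with monodromy $2$. Consider the virtual $w$-forms
$$
\chi\otimes\langle t\rangle\otimes(\operatorname{sign}-1),\qquad t=1,2 .
$$
They give $(d,e)=(a,0)$ and $(a,a)$, where $a$ generates $H^1(\mathbb{RP}^\infty)$. By uniqueness of the null-homotopy, their maps to $\mathbb L^{\{\pm1\}}(\mathbb F_5)$ factor through
$$
\chi\wedge1:(S^1\otimes\mathbb L)\wedge\mathbb{RP}^\infty\to\mathbb L\wedge\mathbb{RP}^\infty .
$$
The summand $\Sigma H\mathbb F_2$ of $S^1\otimes H\mathbb F_2$ belonging to $[S^1]$ is mapped to $\mathbb L$ by an $H\mathbb Z$-module map. This map is null, because $L_1(\mathbb F_5)=L_2(\mathbb F_5)=0$. So $\phi$ vanishes on $[S^1]\times H_*(\mathbb{RP}^\infty)$, and all $\beta_r$ and $\gamma_r$ are zero. $\square$

**Theorem 3.9.** *Let $\pi$ be a finite group with any orientation character. If $j\ge1$, $1\le i\le4$ and $i\equiv j$, then*
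$$
\kappa_j=\kappa_i\circ\rho_j:H_j(\pi)\to L'_{j+2}(\pi,w)_{(2)} .
$$

*Proof.* Let $\pi$ be a $2$-group and $\xi\in N_n(B\pi)$. By (2.6) and Theorem 3.3, it suffices to show that $\xi$ assembles to zero in $L'_n(\mathbb F_5\pi)$. Choose a lift $\tilde\xi$, and let $s\in L^S_n(\mathbb F_5\pi)$ be its assembly. By (2.3), we must show that $\ell(s)=0$ for every homomorphism $\ell$ on $L^S_n(\mathbb F_5\pi)$ with $\ell\partial=0$.

The algebra $\mathbb F_5\pi$ is semisimple. By (a) and (b), the group $L^S_n(\mathbb F_5\pi)$ is a sum of copies of $\mathbb Z/2$. For $n\equiv0,3$ there is one copy for each simple module carrying a skew $w$-form over its field of endomorphisms. For $n\equiv1,2$ the same holds with symmetric $w$-forms. The component of $s$ at such a module $V$ is $s_V(\tilde\xi)$. Thus for $n\equiv0,3$ we have $s=0$ by Proposition 3.6.

For $n\equiv1,2$, let $V$ be the orthogonal sum of the simple modules on whose summands $\ell$ is nonzero. For $n\equiv2$ we first extend scalars in each of them to $\overline{\mathbb F}_5$. For $n\equiv1$ we restrict scalars to $\mathbb F_5$, using the trace. By (b), these changes of field are isomorphisms on $L^S_n$; in the second case this holds because the norm is onto. Hence $\ell(s)=s_V(\tilde\xi)$. Moreover, on
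$$
\widehat H^{n+1}(\mathbb F_5^\times\times\pi^{ab})
$$
the map $\ell\partial$ is induced by the determinant of $V$.

Let $n\equiv2$. The elements $tg$ with $t^2=w(g)$ are Tate cocycles, so they all have determinant $1$ on $V$. Taking $tg=-1$, we see that $V$ has even rank $2m$. It then follows that $\det V=w^m$. Proposition 3.7 gives $\ell(s)=0$.

Let $n\equiv1$. The scalar $2$ is a Tate cocycle, so its determinant is a square and $V$ has even rank. If the discriminant of $V$ is a square, Proposition 3.8 gives $\ell(s)=0$.

Otherwise consider the central extension $\{tg:t^2=w(g)\}$ of $\pi$ by $\{\pm1\}$, which acts on $V$ by isometries. The spinor norm of $-1$ is the discriminant, so the spinor norm splits this extension. Hence $w=\chi^2$ for a character $\chi:\pi\to\mathbb F_5^\times$. Add $\chi\otimes\langle1\rangle$ and $\chi\otimes\langle2\rangle$ to $V$. This makes the discriminant a square. It does not change $s_V$, since both added forms give the projection to the same summand $\mathbb Z/2$. Proposition 3.8 now applies. $\square$

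## 4. Examples and applications

Return to a normal map $f:M\to X$ as in section 1. Choose $i\in\{1,2,3,4\}$ with $i\equiv n-2$, and define $b_i(f)\in H_i(\pi)$ by
$$
\langle y,b_i(f)\rangle=\big\langle\Psi_i(c^*y)\,v_+^2\,k(f),\,[X]\big\rangle,\qquad y\in H^i(\pi).\tag{4.1}
$$

**Theorem 4.1.** *Let $X$ be a closed nonorientable $n$-manifold with finite fundamental group. In $L'_n(\pi,w)$, and hence in $L^h_n(\pi,w)$, the surgery obstruction of a degree one normal map $f:M\to X$ is*
$$
\sigma(f)=
\begin{cases}
\kappa_2(b_2(f)), & n\equiv0,\\
\kappa_3(b_3(f)), & n\equiv1,\\
\kappa_0(x_0(f))+\kappa_4(b_4(f)), & n\equiv2,\\
\kappa_1(b_1(f)), & n\equiv3.
\end{cases}
$$

*Proof.* We have $b_i(f)=\sum_{j\ge1}\rho_jx_j(f)$. Substitute Theorems 3.2 and 3.9 into (1.3). $\square$

The splitting invariants of [6], [12], and [13] show that certain elements are not realized by closed manifolds. We can now say exactly which elements are realized.

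**Corollary 4.2.** *Let $\pi$ be finite, $w$ nontrivial, and $n\ge5$. In $L'_n(\pi,w)$ and in $L^h_n(\pi,w)$, the subgroup generated by the obstructions of normal maps of closed $n$-manifolds is*
$$
\operatorname{Im}\kappa_2,\qquad \operatorname{Im}\kappa_3,\qquad \operatorname{Im}\kappa_0+\operatorname{Im}\kappa_4,\qquad \operatorname{Im}\kappa_1
$$
*for $n\equiv0,1,2,3$, respectively. In particular, it is an elementary abelian $2$-group and depends only on $n$ modulo $4$.*

*Proof.* One inclusion is Theorem 4.1. Conversely, by [7, §4] the subgroup contains the image of $\kappa_j$ whenever $j\equiv n-2$ and $j\le n-2$. For $n\ge5$ this includes all the maps listed. $\square$

Consider, for example, the group $\mathbb Z/2$ with nontrivial $w$, which belongs to the even-dimensional real projective spaces. Its Wall groups vanish in odd degrees and are detected by the ordinary Arf invariant in even degrees [22]. By (2.6) and (3.5), the ordinary Arf invariant of $\kappa_j(x)$ is $\langle\nu,x\rangle$. So for this group $\kappa_j\ne0$ exactly when $j+2$ is a power of $2$. Since $\nu v_+^2=v^2$, we recover the classical formula $\sigma(f)=\langle v^2k(f),[X]\rangle$.

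To obtain all the degrees allowed by Theorem 3.9 we need larger groups.

**Lemma 4.3.** *Let $Q$ be an elementary abelian $2$-group of rank $r\ge3$. There is an epimorphism $p:\pi\to Q$, whose kernel is a finite elementary abelian $2$-group, such that:*

*i) every element of $\pi$ that is conjugate to its inverse lies in $\ker p$;*

*ii) the map $p_*:H_j(\pi)\to H_j(Q)$ is onto for $j\le2^{r-2}$.*

*Proof.* For each subgroup $C\subset Q$ of rank two, let $\widetilde C$ be the universal central extension of $C$ that has two generators $x,y$ and an elementary abelian kernel. This kernel is $\mathbb F_2^3$, with basis $x^2,y^2,[x,y]$. If an element of $\widetilde C$ has nontrivial image in $C$, its square lies outside the commutator subgroup. So it is not conjugate to its inverse.

By Shapiro's lemma, $\widetilde C$ defines a class in $H^2(Q;\mathbb F_2[Q/C]^3)$. Let $\pi$ be the extension of $Q$ by
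$$
\bigoplus_C\mathbb F_2[Q/C]^3
$$
given by these classes. Each group $p^{-1}(C)$ maps to $\widetilde C$ over $C$. Any two elements of $\pi$ lie in some $p^{-1}(C)$, and i) follows.

For ii) we use the classical localization argument. The cohomology of $\ker p$ is the symmetric algebra on a permutation module whose orbits have size $2^{r-2}$. In degrees $0<q<2^{r-2}$, every monomial has a proper stabilizer. The corresponding rows of the spectral sequence of the extension are therefore annihilated by the product of all nonzero classes in $H^1(Q)$. Since $H^*(Q)$ is a domain, these rows send no nonzero differential to the bottom row. Hence $p^*$ is injective in degrees at most $2^{r-2}$. $\square$

The $2$-adic detection in the next proof follows the method used for oriented manifolds in [8, §7] and [11].

**Theorem 4.4.** *If $j+2$ is not a sum of two powers of $2$, then $\kappa_j=0$ for every finite group and every orientation character.*

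*Conversely, for every $J$ there is a finite group $\pi$ of exponent $4$, with a nontrivial $w$, such that $\kappa_j$ is nonzero in $L^h_{j+2}(\pi,w)$ for every $j\le J$ for which $j+2$ is a sum of two powers of $2$. For such $j>0$ its image does not come from the trivial group.*

*Proof.* The operations (1.5) have components only in the degrees
$$
1,\qquad 2,\qquad 2^s+2^{s'}-2,\qquad 2^s-1,\qquad 2^s\qquad(s,s'\ge2).
$$
The first assertion follows from Theorem 3.9.

For the converse take $p:\pi\to Q$ from Lemma 4.3, with $2^{r-2}\ge J$. Choose independent classes $w,a\in H^1(Q)$. The group $\pi$ has exponent $4$, so it has equally many irreducible real and rational representations. Thus $Wh'(\mathbb Z\pi)=0$ (see [15]), and $L'_*(\pi,w)=L^h_*(\pi,w)$.

The map $\kappa_0$ is detected by the ordinary Arf invariant. Let $j>0$, with $j+2$ a sum of two powers of $2$. The series
$$
\nu\,Sq^{-1}a=\sum_{l\ge0,\ s\ge1}a^{2^l}w^{2^s-2}
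$$
has a nonzero component of degree $j$ in $H^*(Q)$. By Lemma 4.3 and (3.5), there is $x\in H_j(\pi)$ with
$$
\langle a,\theta(p_*x)\rangle\ne0 .\tag{4.2}
$$

For $A=\mathbb Z_2$ or $R_2$, property (c) gives $L^h_*(A\pi)=L_*(A)$. So (2.4) yields a natural splitting
$$
L'_n(A\pi)=L_n(A)\oplus\widehat H^{n+1}(Wh'(A\pi)).
$$
By Lemma 3.1, the second component of the assembly of $x$ over $R_2$ corresponds to an element $h\in\widehat H^j(\pi^{ab})$.

The invariant (4.2) factors through $L'_j(R_2Q)\to\pi_jP_{R_2}(Q)^t$, and it vanishes on the summand $L_j(R_2)$. Hence $p_*h\ne0$ in $\widehat H^j(Q)$.

The transfer maps the sequence (2.7) for $R_2$ to the sequence for $\mathbb Z_2$. It is the trace on the middle term and the identity on $\pi^{ab}$. So the second component of $\kappa_j(x)$ in $L'_{j+2}(\mathbb Z_2\pi)$ is the coboundary of $h$ in the sequence for $\mathbb Z_2$.

Suppose that this component is zero. Then $h$ comes from $\widehat H^j(I(\mathbb Z_2\pi))$. The conjugacy classes contained in $\ker p$ span a submodule $I_0$, which is invariant under (3.1). All squares lie in $\ker p$. By Lemma 4.3, the involution therefore permutes the basis of $I(\mathbb Z_2\pi)/I_0$ freely, up to signs. So $h$ comes from $\widehat H^j(I_0)$. But $p\omega$ vanishes on $I_0$, and we obtain $p_*h=0$, a contradiction. $\square$

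In particular, the term $\operatorname{Im}\kappa_4$ cannot be omitted from Corollary 4.2. The bound $4$ on the homological degree is the best possible for nonorientable manifolds.
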